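\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\x{\mathbf x}
\def\vol{\mathrm{vol}}
\def\re{\mathrm{Re}\,}
\def\supp{\mathrm{supp}\,}

\newtheorem*{conj}{Thomas--Yau Conjecture}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title[Almost calibrated singularities]{Finite Time Singularities for Almost Calibrated Lagrangian Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every closed embedded Lagrangian in a compact Calabi--Yau manifold of complex dimension $n\geq 2$ has a Hamiltonian deformation, supported in an arbitrarily small ball and changing the Lagrangian angle by less than $\pi/6+\varepsilon$, whose mean curvature flow becomes singular in finite time. This gives counterexamples to the Thomas--Yau conjecture, with its stability hypothesis, in every dimension $n\geq 2$. The constant $\pi/6$ cannot be replaced by zero: in the class of an unobstructed special Lagrangian, small oscillation of the angle implies long time existence and convergence.
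\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega,J,\Omega)$ be a compact Calabi--Yau manifold of complex dimension $n$. On an oriented Lagrangian $L$ we have $\Omega|_L=e^{i\theta}\vol_L$, and $\theta$ is the \emph{Lagrangian angle}. One calls $L$ \emph{special Lagrangian} if $\theta$ is constant, and \emph{almost calibrated} if $\theta$ has a real lift of oscillation less than $\pi$. Special Lagrangians minimize volume in their homology class, and mean curvature flow preserves the Lagrangian condition \cite{smoczyk}. One may therefore hope to find special Lagrangians as limits of the flow.

Thomas and Yau \cite[Section 7]{TY} proposed conditions under which this should work. We state them for almost calibrated Lagrangians, as in \cite[Definition 1.1]{neves13}. For such a Lagrangian the period $Z(L)=\int_L\Omega$ is nonzero, and we write $Z(L)=|Z(L)|e^{i\phi(L)}$.

\begin{defi}\label{stable}
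An almost calibrated $L$ with $\phi(L)=0$ is \emph{flow-stable} if it satisfies one of the following conditions for all connected sums $L_1\#L_2$ of almost calibrated Lagrangians that are Hamiltonian isotopic to $L$.
\begin{itemize}
\item[(S1)] The interval between $\phi(L_1)$ and $\phi(L_2)$ is not contained in $(\inf_L\theta,\sup_L\theta)$.
\item[(S2)] $\vol(L)\leq |Z(L_1)|+|Z(L_2)|$.
\end{itemize}
\end{defi}

\begin{conj}
The mean curvature flow of a flow-stable Lagrangian exists for all time and converges to a special Lagrangian.
\end{conj}

Neves \cite{neves13} proved that, for $n=2$, every embedded Lagrangian is Hamiltonian isotopic to one whose flow becomes singular. His examples have oscillation larger than $\pi$, so the conjecture does not apply to them. Joyce \cite[Section 1]{joyce} pointed this out, and wrote that he expected counterexamples but knew of none.

Almost calibrated singularities have been constructed under symmetry assumptions, in $\C^n$ by Neves \cite{neves07} and by Stolarski and Su \cite{SS}, and in Gibbons--Hawking spaces by Lotay and Oliveira \cite{LO}. The work closest to ours is by Sz\'ekelyhidi \cite{sz}. Answering a question of Neves, he found a compact Calabi--Yau surface in which, for every $\delta>0$, some special Lagrangian is Hamiltonian isotopic to a Lagrangian of oscillation at most $\delta$ that develops a neck pinch. That result concerns particular classes in a particular surface. We show that almost calibrated singularities occur in the class of every embedded special Lagrangian, in every dimension $n\geq2$.

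\begin{thma}
Let $M$ be a compact Calabi--Yau manifold of complex dimension $n\geq 2$, let $\Sigma\subset M$ be a closed embedded Lagrangian, and let $p\in\Sigma$ and $\varepsilon>0$. There is a Hamiltonian diffeomorphism $\Psi$, generated by a Hamiltonian supported in $B_\varepsilon(p)$, such that $L=\Psi(\Sigma)$ has the following properties.
\begin{itemize}
\item[i)] $|\theta_L\circ\Psi-\theta_\Sigma|<\pi/6+\varepsilon$ and $\vol(L)<\vol(\Sigma)+\varepsilon$.
\item[ii)] The mean curvature flow of $L$, and of every Lagrangian sufficiently close to $L$ in $C^\infty$, develops a singularity before time $\varepsilon$.
\end{itemize}
\end{thma}

Here $\theta_L\circ\Psi-\theta_\Sigma$ is the real valued function that vanishes outside $B_\varepsilon(p)$. We make no assumption on the Maslov class of $\Sigma$.

\begin{corb}
Let $n\geq2$ and let $\Sigma\subset M$ be a closed connected embedded special Lagrangian. Suppose that every nonzero period of $\Omega$ over a closed Lagrangian has modulus at least $\vol(\Sigma)$. Then $\Sigma$ is Hamiltonian isotopic to an almost calibrated Lagrangian that satisfies both {\rm(S1)} and {\rm(S2)} and whose flow develops a finite time singularity.

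Such pairs $(M,\Sigma)$ exist for all $n\geq 2$, and for $n=2$ one can take $M$ to be a K3 surface. Hence the Thomas--Yau conjecture fails in every dimension $n\geq2$.
\end{corb}

It is natural to ask whether Theorem A holds with $0$ in place of $\pi/6$. It does not.

\begin{thmc}
Let $\Sigma\subset M$ be a closed connected embedded special Lagrangian that is unobstructed in the sense of Floer theory. There is $\delta_0>0$ such that, if $L$ is Hamiltonian isotopic to $\Sigma$ and $\theta_L$ has oscillation less than $\delta_0$, then the mean curvature flow of $L$ exists for all time and converges smoothly to $\Sigma$.
\end{thmc}

\begin{rmk}
\begin{enumerate}
\item[1)] Unobstructed means relatively spin and admitting a bounding cochain \cite{FOOO}. Examples are linear tori in flat tori and spheres of dimension $n\geq3$. Theorem C makes no assumption on the curvature of $L$.
\item[2)] For $\Sigma$ as in Theorem C and $n\geq2$, the infimum of the oscillations of the Lagrangians in its class that become singular lies in $(0,\pi/3]$. We do not know its value. Remark \ref{sharp} explains why $\pi/3$ is the limit of our construction.
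\item[3)] The mechanism is not the neck pinch of \cite{neves13,sz}. It is suggested by the collapse of teardrops conjectured by Joyce \cite[Conjecture 3.33]{joyce}. Our proof is by contradiction and does not identify the singularity.
\end{enumerate}
\end{rmk}

\section{Preliminaries and sketch of proof}

\subsection{Preliminaries}\label{prelim}
We write points of $\C^n=\C\times\C^{n-1}$ as $\x=(w,z)$, with $w=x+i\xi$ and $z=y+i\eta$. We set $z'=(z_2,\dots,z_{n-1})$ and $\rho=|(w,z_1)|$. The subspace $\{w=0,\ \eta=0\}$ is called the \emph{axis} and is identified with $\R^{n-1}$. The Liouville form is
$$\lambda=x\,d\xi-\xi\,dx+y\cdot d\eta-\eta\cdot dy,$$
and $\beta$ always denotes a primitive of $\lambda$ on a Lagrangian. On the graph of $df$ over $\R^n$, the angle $\theta$ is the sum of the arctangents of the eigenvalues of $D^2f$, and one can take $\beta=(x,y)\cdot Df-2f$.

Along Lagrangian mean curvature flow in $\C^n$ one can choose $\beta$ so that, for every constant $\sigma$,
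\begin{equation}\label{evol}
(\partial_t-\Delta)\theta=0,\qquad(\partial_t-\Delta)\beta=-2\theta,\qquad
\nabla(\beta+2\sigma\theta)=J(\x^\perp-2\sigma H);
\end{equation}
see \cite{neves07}. The backwards heat kernel is
$$\Phi(\x_0,t_0)(\x,t)=(4\pi(t_0-t))^{-n/2}\exp\left(-\frac{|\x-\x_0|^2}{4(t_0-t)}\right).$$

We fix $\delta\in(\pi/6,\pi/4)$. The angle $\theta$ is a continuous function on the compact set of unoriented Lagrangian planes with $|\theta|\leq\delta$. Closed conditions on $\theta$ therefore pass to varifold limits.

We use three facts about weak solutions.
\begin{itemize}
\item[(F1)] \cite[7.1]{ilmanen} A sequence of flows with locally bounded mass has a subsequence that converges to an integral Brakke flow $(\mu_t)$, as Radon measures for every $t$. For almost every $t$, a further subsequence converges as varifolds.
\item[(F2)] The support of an integral Brakke flow of hypersurfaces is a weak set flow \cite[10.5]{ilmanen}. Two weak set flows in Euclidean space, compact or not, that start at positive distance remain disjoint \cite{white24}.
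\item[(F3)] \cite{AA} A stationary integral $1$-varifold in a Riemannian manifold is a locally finite sum of geodesic segments.
\end{itemize}

\subsection{Sketch of proof}
We describe the proof of Theorem A in $\C^n$.

\medskip\noindent{\bf First step:} We deform $\R^n$, keeping $|\theta|<\delta$, until it contains two sheets that nearly cross along the axis. At a small scale $\kappa$, the sheets look near a point $y$ of the axis like two planes with angles $\pm\alpha(y)$. For $y_1<0$ the crossing is rounded off, as for the two branches of a hyperbola. For $y_1>0$ the sheets pass each other at a distance of order $\kappa^2$. This is also the large scale shape of the translating solitons of Joyce, Lee and Tsui \cite{JLT}.

For $y_1\geq0$, the values of $\beta$ on the two sheets determine a number $\tau(y)$ such that $\beta-2\tau(y)\theta$ vanishes on both. We arrange that $\tau$ is smaller at some point $y_*$ than on a sphere around $y_*$.

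\medskip\noindent{\bf Second step:} Assume that the flow stays smooth, magnify it by $1/\kappa$ around $y$, and let $\kappa\to0$. The function $\beta+2(t-\tau(y))\theta$ solves the heat equation and vanishes initially. So the limit is static until time $\tau(y)$ and self-expanding afterwards. At a fixed later time it either contains the axis or stays a definite distance from it. For $y_1<0$ a barrier shows that it stays away.

\medskip\noindent{\bf Third step:} For some time after $\tau(y_*)$, the sheets are still separate over the sphere around $y_*$. The maximum principle keeps them separate inside the sphere, and so the limit at $y_*$ contains the axis. Moving $y$ continuously from $y_*$ into $\{y_1<0\}$ gives a limit that satisfies neither alternative.

\medskip
The use of $\beta+2t\theta$ to produce self-expanders is due to Neves \cite[Section 4]{neves13}. Linear relations between solutions of the heat equation, near two planes that meet along a line, were used by Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} to recognize translators.

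\subsection{Organization}
The three steps occupy Sections \ref{first}, \ref{second} and \ref{third}. Theorem A and Corollary B are proved in Section \ref{main}. Section \ref{small} contains the proof of Theorem C and is independent of the others. The Appendix deals with the errors caused by the curvature of $M$.

\section{First Step: The initial condition}\label{first}

\subsection{Setup of Section \ref{first}}
Let $Y=\{y\in\R^{n-1}:|y|\leq2\}$, regarded as part of the axis, and let $y_*=(1,0,\dots,0)$. Given an exact Lagrangian $L^\kappa$ with primitive $\beta$, and $y\in Y$, set
\begin{equation}\label{recenter}
L^\kappa_y=\kappa^{-1}(L^\kappa-y),\qquad\text{with the primitive }\kappa^{-2}(\beta-y\cdot\eta).
\end{equation}
We denote this primitive by $\beta$ as well.

\subsection{Main result}

\begin{thm}\label{model}
There are constants $a,c>0$, a closed ball $K\subset Y\cap\{y_1>0\}$ centered at $y_*$, and a smooth function $\alpha:Y\to[\alpha_0,\delta)$, where $\alpha_0=\arctan a$, such that $\tau(y)=ac\,y_1^2/\alpha(y)$ satisfies
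\begin{equation}\label{locmin}
\tau(y_*)<\min_{\partial K}\tau
\end{equation}
and the following holds.

For every small $\kappa>0$ there is a Lagrangian $L^\kappa$ with $|\theta|<\delta$ that is the image of $\R^n$ under a compactly supported Hamiltonian isotopy. If $\kappa_i\to0$ and $y^i\to y$ in $Y$, then $L_i=L^{\kappa_i}_{y^i}$ has these properties.
\begin{itemize}
\item[i)] For all $k,s>0$ we have $\sup_i\int_{L_i}(1+|\x|+|\beta|)^ke^{-|\x|^2/s}<\infty$.
\item[ii)] Suppose $y_1\geq0$ and put $P^\pm=e^{\pm i\alpha(y)}\R\times\R^{n-1}$. For every continuous $\zeta$ with compact support,
$$\int_{L_i}\zeta(\x,\theta,\beta)\longrightarrow\sum_\pm\int_{P^\pm}\zeta\big(\x,\pm\alpha(y),\pm2\tau(y)\alpha(y)\big).$$
\item[iii)] If $y\in K$, then on compact sets $L_i$ consists of two sheets, which converge smoothly to $P^+$ and $P^-$.
\item[iv)] If $y_1<0$, then $L_i$ converges to a measure supported in
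$$\{\eta=0,\ |\xi|\geq a\max(|x|,\varrho)\}\quad\text{for some }\varrho>0.$$
\end{itemize}
\end{thm}

\begin{rmk}
We first join $\R^2$ to a two-sheeted cone in $\C^2$ by a path of cones. This is where $\pi/6$ appears. We then run through the path slowly, as a function of $\log\rho$ and $z'$, to obtain a compactly supported deformation of $\R^n$.
\end{rmk}

\subsection{Paths of cones}
A \emph{$\delta$-cone} is the cone in $\C^2\setminus\{0\}$ over an embedded Legendrian circle in $S^3$, on which $|\theta|<\delta$.

Let $(r,\varphi)$ be polar coordinates on $\R^2$ and let $h$ be a smooth function with $h(\varphi+2\pi)=-h(\varphi)$. Then $r^2h(\varphi)$ is two-valued, and the graph of its differential is an immersed Lagrangian cone $\mathcal C(h)$ with $|\theta|\leq C\|h\|_{C^2}$. This cone is embedded if $h$ and $h'$ have no common zero.

Let $\mathcal H$ be the set of such $h$ that have exactly three zeros in $[0,2\pi)$, all simple. This set is path connected. Indeed, an isotopy of the circle makes the zeros of two given elements agree, a shift of $\varphi$ by $2\pi$ makes their signs agree, and one can then interpolate linearly.

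\begin{lemm}\label{cones}
For every $h\in\mathcal H$ and all small $a>0$, there is a smooth path of $\delta$-cones from $\R^2$ to $\mathcal C(ah)$.
\end{lemm}

\begin{proof}
Let $G_0(\varphi)=\cos^2\varphi-3\sin^2\varphi$ for $|\varphi|\leq\pi/6$, and extend it by $G_0(\varphi+\pi/3)=-G_0(\varphi)$. This is a $C^{1,1}$ function with six simple zeros. For any $G$, the Hessian of $r^2G(\varphi)$ has
$$\mathrm{tr}=G''+4G,\qquad\det=2G(\mathrm{tr}-2G)-(G')^2.$$
For $G_0$ we have $\det=-12$ and $\mathrm{tr}=\pm4$, and the trace jumps only at the zeros of $G_0$.

Let $G$ be a mollification of $G_0$ and let $f=r^2G$. Then $|\mathrm{tr}|\leq4$, and $\det$ tends uniformly to $-12$ as the mollification becomes finer. On the graph of $s\,df$, for any $s\geq0$,
$$|\tan\theta|=\frac{s\,|\mathrm{tr}|}{1-s^2\det}\leq\frac{2}{\sqrt{-\det}}.$$
The right side tends to $1/\sqrt3=\tan(\pi/6)$. We can therefore fix $G$, with six simple zeros, so that all these graphs are $\delta$-cones.

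The map $(w,z)\mapsto(iw,-iz)$ lies in the connected group $SU(2)$, which preserves $\theta$. It takes the graph of $s\,df$ to the cone parametrized by $X\in\R^2\setminus\{0\}$ as
$$(x,y)=(-\partial_1f,\partial_2f)(X),\qquad(\xi,\eta)=s^{-1}(X_1,-X_2).$$
The map $X\mapsto(x,y)$ is an even local diffeomorphism, homogeneous of degree one. We have $\partial_1f+i\partial_2f=re^{i\varphi}(2G+iG')$, and $2G+iG'$ has winding number $-3$. So this map is a double cover of $\R^2\setminus\{0\}$ with deck transformation $X\mapsto-X$. The function $f$ is odd, and Euler's identity gives $\xi\,dx+\eta\,dy=-s^{-1}df$. The rotated cone is therefore $\mathcal C(h_*/s)$, for some $h_*\in\mathcal H$ independent of $s$.

Finally, join $h_*$ to $h$ in $\mathcal H$, multiply this path by $a$, and take $s=1/a$. For small $a$ the resulting cones are $\delta$-cones.
\end{proof}

\begin{rmk}\label{sharp}
This remark is not used later. The link of a $\delta$-cone is a loop in $SU(2)$ whose logarithmic derivative lies in a plane sector of angle $2\delta$. Such loops are lifted Frenet frames of closed curves in $S^2$ with constrained curvature. The plane corresponds to a circle traversed twice, and the double plane to a circle traversed four times. By a theorem of Saldanha and Z\"uhlke \cite{SZ}, these lie in the same component exactly when $2\delta>\pi/3$. So $\pi/6$ is optimal in Lemma \ref{cones}.
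\end{rmk}

\subsection{The two-sheeted model}
Fix a smooth even function $m>0$ with $m(q)\geq|q|$, and with equality for $|q|\geq1$. Let $Q(q)=\int_0^qm$. Then $Q$ is odd, and $Q(q)=q^2/2+c$ for $q\geq1$, where $c>0$. Fix an even cut-off function $\chi\geq0$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For small $\kappa$ define, on $\R^2$,
$$g_\kappa(x,y)=\begin{cases}\kappa^2y^2\,Q\big(|x|/(\kappa|y|)\big)&\text{if }y<0\text{ and }|x|\leq\kappa|y|,\\[2pt] x^2/2-c\kappa^2y|y|\chi(x/y)&\text{otherwise.}\end{cases}$$
The two formulas agree for $y<0$ and $\kappa|y|\leq|x|\leq|y|$. Since $Q$ is odd, $g_\kappa$ continues smoothly into $-g_\kappa$ across the negative $y$-axis. Thus $\pm g_\kappa=r^2h_\kappa$ with $h_\kappa$ smooth.

The zeros of $g_\kappa$ are the negative $y$-axis and the two rays $x=\pm\sqrt{2c}\,\kappa y$, $y>0$. All three are simple, so $h_\kappa\in\mathcal H$. The second derivatives of the first formula are, up to sign,
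$$m',\qquad\kappa(m-qm'),\qquad\kappa^2(2Q-2qm+q^2m'),$$
evaluated at some $q\in[0,1]$. Hence $h_\kappa$ is bounded in $C^2$ for $0<\kappa\leq\kappa_0$. Apply Lemma \ref{cones} to $h_{\kappa_0}$ and then decrease $\kappa$. We obtain $a>0$, independent of $\kappa$, such that each $\mathcal C(ah_\kappa)$ has $|\theta|<\delta/2$ and is joined to $\R^2$ by a path of $\delta$-cones.

Next fix $\psi\geq0$ in $C_c^\infty(B_1\subset\R^n)$ with $\psi(0)=1$. For small $b,r_0>0$ set, on $\R^n$,
$$f_\kappa(x,y)=a\,g_\kappa(x,y_1)+\frac b2\,x^2\,\psi\left(\frac{(x,y-y_*)}{r_0}\right).$$
Let $V_\kappa$ be the graph of $\pm df_\kappa$, with the primitive $\pm((x,y)\cdot Df_\kappa-2f_\kappa)$. The Hessian of the second term is $O(b)$, uniformly in $r_0$. On the support of that term, $f_\kappa=\frac12(a+b\psi)x^2-ac\kappa^2y_1^2$. So, if $b$ is small, we have there $\partial_xf_\kappa\neq0$ for $x\neq0$ and $\partial_{y_1}f_\kappa\neq0$ for $x=0$.

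We fix such a $b$, also small enough that $|\theta|<\delta$. Then $V_\kappa$ is embedded away from $\{\rho=0\}$, and so is the corresponding graph for every smaller value of $b$. Hence $V_\kappa$ is obtained from $\mathcal C(ah_\kappa)\times\R^{n-2}$ by a Hamiltonian isotopy supported near $y_*$.

Let $K$ be the closed ball of radius $r_0$ around $y_*$ and let
$$\alpha(y)=\arctan\big(a+b\psi(0,(y-y_*)/r_0)\big).$$
Then $\tau(y_*)=ac/\arctan(a+b)$ and $\min_{\partial K}\tau=ac(1-r_0)^2/\arctan a$. We fix $r_0$ so small that \eqref{locmin} holds.

\begin{lemm}\label{cutoff}
Fix $\kappa$. For every small $s>0$ there is a Lagrangian $L$ with $|\theta|<\delta$, the image of $\R^n$ under a compactly supported Hamiltonian isotopy, such that $L$ and its primitive agree with those of $V_\kappa$ on
$$U_s=\{s\leq\rho\leq1/s,\ |z'|\leq1/s\}.$$
Moreover, with $C$ independent of $s$ and for all $\x_0$ and $r$,
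$$\vol(L\cap B_r(\x_0))\leq Cr^n,\quad\vol(L\cap B_r\cap\{\rho\leq s\})\leq Cs^2r^{n-2},\quad|\beta|\leq C(1+|\x|^2).$$
\end{lemm}

\begin{proof}
We may take $b=0$ and apply the isotopy supported near $y_*$ afterwards. Let $(\mathcal C_\sigma)_{0\leq\sigma\leq1}$ be a path of $\delta$-cones from $\R^2$ to $\mathcal C(ah_\kappa)$. By the Legendrian isotopy extension theorem there are Hamiltonians $E_\sigma$ on $\C^2\setminus\{0\}$, homogeneous of degree two, whose flow $\Theta_\sigma$ takes $\R^2$ to $\mathcal C_\sigma$. We regard them as functions on $\C^n$ independent of $z'$. Then $|D^kE_\sigma|\leq C_k\rho^{2-k}$, and likewise for the derivatives in $\sigma$.

Given $\epsilon,s'>0$, choose $\varsigma\in C_c^\infty(\{\rho>0\})$ with values in $[0,1]$, equal to $1$ on $U_{s'}$, and with
$$\rho|D\varsigma|+\rho^2|D^2\varsigma|\leq\epsilon.$$
One can take the product of slowly varying functions of $\log\rho$ and of $z'$, chosen in that order. Let $(\Psi_t)_{0\leq t\leq1}$ be the flow of the Hamiltonian $W_t=\varsigma E_{t\varsigma}$. We have $|DW_t|\leq C\rho$ and $|D^2W_t|\leq C$. So $\Psi_t$ is uniformly bi-Lipschitz and changes $\rho$ and $|\x|$ by bounded factors.

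Fix $\x_0$ with $\rho(\x_0)>0$ and let $\varsigma_0=\varsigma(\x_0)$. Along the trajectory of $\x_0$ we have $\varsigma=\varsigma_0+O(\epsilon)$. There, the first and second derivatives of $W_t$ differ from those of $\varsigma_0E_{t\varsigma_0}$ by $O(\epsilon\rho)$ and $O(\epsilon)$ respectively. The flow of the latter Hamiltonian is $\Theta_{t\varsigma_0}$. By Gronwall's inequality, at $\x_0$,
$$|\Psi_t-\Theta_{t\varsigma_0}|\leq C\epsilon\rho,\qquad|D\Psi_t-D\Theta_{t\varsigma_0}|\leq C\epsilon.$$
Thus each tangent plane of $L=\Psi_1(\R^n)$ is within $C\epsilon$ of a tangent plane of some $\mathcal C_\sigma\times\R^{n-2}$. For small $\epsilon$ this gives $|\theta|<\delta$.

If $s'=s/C$, then $\Psi_1^{-1}=\Theta_1^{-1}$ on $U_s$, so $L=V_\kappa$ there. This part of $L$ is connected, so the primitives can be made to agree on it. The three estimates follow from the bi-Lipschitz bound and $|\nabla\beta|\leq|\x|$.
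\end{proof}

\subsection{Proof of Theorem \ref{model}}
We first check i)--iv) for $V_\kappa$. After the rescaling \eqref{recenter}, it is the graph of $\pm d\tilde f_i$, where
$$\tilde f_i(X)=\kappa_i^{-2}f_{\kappa_i}\big((0,y^i)+\kappa_iX\big),$$
with primitive $\pm(X\cdot D\tilde f_i-2\tilde f_i)$. The Hessians of these two-valued functions are uniformly bounded, and so are $\tilde f_i(0)$ and $D\tilde f_i(0)$. This gives uniform area ratios and $|\beta|\leq C(1+|\x|^2)$, and hence i).

If $y_1\geq0$, then $\tilde f_i$ converges in $C^2_{loc}(\{x\neq0\})$ to
$$\tfrac12\tan\alpha(y)\,x^2-ac\,y_1^2,$$
where $y$ is the limit point and the second term is constant. The graph of the differential of this function is $P^+$. It has $\theta=\alpha(y)$ and $\beta=2acy_1^2=2\tau(y)\alpha(y)$. This gives ii). If $y\in K$, the convergence is smooth on all compact sets, which gives iii). If $y_1<0$, the limit of the graphs is $\{\eta=0,\ \xi=\pm a|y_1|m(x/|y_1|)\}$, which gives iv).

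Now let $L^\kappa$ be given by Lemma \ref{cutoff} with $s=s(\kappa)\leq\kappa$. By the estimates in that lemma, we can take $s$ so small that the parts of $L^\kappa$ and $V_\kappa$ outside $U_s$ contribute at most $\kappa$ to
$$\int(1+|\x|+|\beta|)^{1/\kappa}e^{-\kappa|\x|^2}$$
after the rescaling \eqref{recenter}, for every $y\in Y$. Then i)--iv) hold for $L^\kappa$ too. \qed

\section{Second Step: Self-similar limits}\label{second}

\subsection{Setup of Section \ref{second}}\label{setup}
Choose a Darboux chart centered at $p$ in which $\Sigma$ is $\R^n$ and whose differential at $p$ is unitary. Multiply $\Omega$ by a constant so that it is standard at $p$. For small $\ell>0$, let $L_{\kappa,\ell}\subset M$ be obtained from $\Sigma$ by replacing $\R^n$ with $\ell L^\kappa$ in the chart.

Embed $M$ isometrically in some $\R^N$ with $p=0$ and $T_pM=\C^n$, and dilate by $(\kappa\ell)^{-1}$. In the dilated chart, $L_{\kappa,\ell}$ is $\kappa^{-1}L^\kappa$. As $\ell\to0$, this chart tends smoothly to the inclusion $\C^n\subset\R^N$. The functions $w,z$ and the form $\lambda$ are taken from the chart, while $\x$, $\perp$ and $\Phi$ refer to $\R^N$. Set
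$$T=1+\max_Y\tau.$$

Consider smooth Lagrangian mean curvature flows $(D^i_t)_{0\leq t\leq T}$ of compact discs in these dilated charts, with $\kappa_i\to0$ and with primitives $\beta$. We call them an \emph{approximating sequence} if the following holds whenever $y^i\to y$ in $Y$, the origin is moved to $y^i/\kappa_i$, and $\beta$ is changed as in \eqref{recenter}. The terms $o(1)$ tend to zero uniformly as $i\to\infty$.
\begin{itemize}
\item[(H1)] The discs $D^i_0$ satisfy i)--iv) of Theorem \ref{model}. The boundaries $\partial D^i_t$ leave every compact set, uniformly in $t$. On the region swept out by the flow, the ambient structure tends to the Euclidean one.
\item[(H2)] $|\theta|\leq\delta$, $(\partial_t-\Delta)\theta=0$ and $(\partial_t-\Delta)|\eta|^2\leq o(1)$. For $0\leq\tau\leq T$, the function $u=\beta+2(t-\tau)\theta$ satisfies
$$(\partial_t-\Delta)u^2\leq-|\x^\perp-2(t-\tau)H|^2+o(1).$$
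\item[(H3)] Let $f$ be $|\eta|^2$, $u^2$, or a fixed smooth nonnegative function of $\theta$. Let $\Phi=\Phi(\x_0,t_0)$, with $\x_0$ in a bounded set and $t_0\leq3T$. For $t<t_0$,
\begin{multline*}
\int_{D^i_t}f\Phi+\frac12\int_0^t\!\!\int_{D^i_s}f\left|H+\frac{(\x-\x_0)^\perp}{2(t_0-s)}\right|^2\Phi\\
\leq\int_{D^i_0}f\Phi+\int_0^t\!\!\int_{D^i_s}(\partial_sf-\Delta f)\Phi+o(1).
\end{multline*}
\end{itemize}
These conditions say that \eqref{evol} and Huisken's monotonicity formula \cite{huisken} hold up to negligible errors. Lemma \ref{local} shows that an approximating sequence exists if the flows of the $L_{\kappa,\ell}$ stay smooth. In this section and the next, we assume that one is given.

Taking $f=1$ in (H3) gives local bounds for the mass and for $\iint|H|^2$. By (F1), a subsequence of the recentered flows converges to an integral Brakke flow $(\mu_t)_{0\leq t\leq T}$. We call it a \emph{limit flow at $y$}. Taking $f=|\eta|^2$ shows that it is supported in $\{\eta=0\}=\C\times\R^{n-1}$.

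\subsection{Main result}

\begin{thm}\label{limits}
There is $d>0$ such that every limit flow at any $y\in Y$ has the following properties.
\begin{itemize}
\item[i)] If $y_1<0$, then $\mu_T(B_d)=0$.
\item[ii)] If $y_1\geq0$, write $\tau=\tau(y)$. Then $\mu_t=P^++P^-$ for $0\leq t<\tau$, and
$$\mu_t=\sqrt{t-\tau}\,\gamma\times\R^{n-1}\quad\text{for }\tau<t\leq T,$$
where $\gamma$ is an integral $1$-varifold in $\C$, nonzero if $\tau>0$. Its support is a union of complete curves. Each of them is either a line through the origin, or avoids $B_d$ and has a horizontal tangent.
\end{itemize}
\end{thm}

\begin{rmk}
Since $T-\tau\geq1$, the measure $\mu_T$ either vanishes on $B_d$ or contains an $n$-plane through the origin. This gap is what Section \ref{main} uses.
\end{rmk}

\subsection{Proof of Theorem \ref{limits}}
We start with the basic estimate. It is stated in the generality needed in Section \ref{third}.

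\begin{lemm}\label{key}
Let $y_1\geq0$ and $\tau=\tau(y)$. Let $\x_i$ be bounded, let $t_i\in(0,3T]$, and put $\Phi_i=\Phi(\x_i,t_i)$. Assume that $\inf t_i>0$ or that $y\in K$. Then $\limsup_i\int_{D^i_0}\Phi_i\leq2$ and
\begin{equation}\label{keyeq}
\lim_{i\to\infty}\int_0^{\min(t_i,T)}\!\!\int_{D^i_t}|\x^\perp-2(t-\tau)H|^2\,\Phi_i=0.
\end{equation}
If $t_i\leq T$, then also $\int_{D^i_t}(1+|\x|^2)\Phi_i\leq C$ for all $t<t_i$.
\end{lemm}

\begin{proof}
Outside a large ball, $\Phi_i(\cdot,0)$ is bounded by a fixed Gaussian, so Theorem \ref{model} i) controls the tails of the initial integrals. Inside the ball we use Theorem \ref{model} ii) if $\inf t_i>0$, and also iii) if $y\in K$. The Gaussian integral over a plane is at most one, and $\beta-2\tau\theta$ vanishes on both limit planes. This gives the first assertion, and $\int_{D^i_0}u^2\Phi_i\to0$. Now \eqref{keyeq} follows from (H2) and (H3) with $f=u^2$.

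For the last assertion, note that $(1+|\x|^2)\Phi_i\leq C\Phi(\x_i,2t_i-t)$ at time $t$, and apply (H3) with $f=1$.
\end{proof}

\noindent{\bf Self-similarity.} Let $y_1\geq0$. For $\zeta\in C_c^\infty$ and $\sigma=|t-\tau|>0$, the first variation formula gives
$$\frac{d}{dt}\left(\sigma^{-\frac n2}\!\int_{D^i_t}\zeta\Big(\frac{\x}{\sqrt\sigma}\Big)\right)=\sigma^{-\frac n2}\!\int_{D^i_t}\left\langle\frac{D\zeta}{\sqrt\sigma}-\zeta H,\ H-\frac{\x^\perp}{2(t-\tau)}\right\rangle+o(1).$$
By \eqref{keyeq} and the bound on $\iint|H|^2$, the right side tends to zero in $L^1$ on compact subintervals of $[0,\tau)$ and of $(\tau,T]$. So $|t-\tau|^{-1/2}\mu_t$ is constant on each of these two intervals. Since $\mu_0=P^++P^-$ is a cone, $\mu_t=P^++P^-$ for $t<\tau$. For $t>\tau$ we have $\mu_t=\sqrt{t-\tau}\,\nu$ for a fixed $\nu$. Brakke's inequality gives
\begin{equation}\label{blowdown}
\limsup_{t\downarrow\tau}\mu_t(\zeta)\leq\int_{P^++P^-}\zeta\qquad\text{for }\zeta\geq0.
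\end{equation}

Suppose $\tau>0$. Since $\re\Omega$ is closed, the time derivative of $\int_{D^i_t}\zeta\cos\theta$ is bounded by $C\int|D\zeta||H|$. For $s<\tau<t$ and $\zeta\geq0$ it follows that $\mu_t(\zeta)\geq\cos\delta\,\mu_s(\zeta)-C\sqrt{t-s}$. Thus $\nu\neq0$.

\medskip\noindent{\bf Reduction to curves.} By (F1) and \eqref{keyeq}, $\nu$ is an integral varifold with $H=\x^\perp/2$, whose tangent planes are Lagrangian with $|\theta|\leq\delta$. Its density is at most $2$ everywhere, by (H3) and Lemma \ref{key}.

A Lagrangian plane contained in $\{\eta=0\}$ contains every $\partial_{y_j}$. Testing the first variation with $\zeta\partial_{y_j}$ gives $\int\partial_{y_j}\zeta\,d\nu=0$. Hence $\nu=\gamma\times\R^{n-1}$, where $\gamma$ is a stationary integral $1$-varifold for the metric $e^{|w|^2/2}|dw|^2$. The angle $\theta$ is now the angle that $\gamma$ makes with the $x$-axis.

By (F3), $\gamma$ is a network of geodesics. At a vertex there are at most four edges, counted with multiplicity, and their unit tangents add up to zero. Three edges would meet at angles $2\pi/3$, which is impossible because $|\theta|\leq\delta<\pi/3$. Two or four unit vectors with sum zero form opposite pairs. So every edge continues smoothly through every vertex, and the support of $\gamma$ is a union of complete geodesics. Each is an entire graph over the $x$-axis.

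\medskip\noindent{\bf The gap.} A geodesic with Euclidean unit normal $N$ has curvature $k=\langle w,N\rangle/2$. Differentiating shows that $\langle w,N\rangle e^{|w|^2/4}$ is constant. So a geodesic through the origin is a line. A geodesic that is tangent to the circle of radius $r>0$ has
$$|k|=\frac r2\,e^{(r^2-|w|^2)/4}.$$
Its angle is strictly monotone, and along any arc on which $|\theta|\leq\delta$ it changes by at most
$$\vartheta(r)=\frac{\sqrt\pi}{\cos\delta}\,r\,e^{r^2/4}.$$
Fix $d>0$ with $\vartheta(d)<\arctan(a/2)$.

Let $\Gamma$ be a geodesic in $\gamma$ at distance $r>0$ from the origin. Its blow-down consists of two rays with different angles. By \eqref{blowdown} these angles are $\pm\alpha(y)$. So $\Gamma$ has a horizontal tangent, and $\vartheta(r)\geq2\alpha_0>\vartheta(d)$. Hence $r>d$, and ii) is proved.

\medskip\noindent{\bf The barrier.} Let $y_1<0$. Consider the geodesic through $w=id$ with horizontal tangent. By the choice of $d$, it is an entire convex graph $\xi=G(x)$ with $d\leq G(x)\leq d+a|x|/2$. For $s>0$ the sets
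$$A_t=\left\{|\xi|\leq\sqrt{t+s}\;G\big(x/\sqrt{t+s}\big)\right\}\times\R^{n-1}$$
are bounded by smooth mean curvature flows in $\C\times\R^{n-1}$, so they form a weak set flow. For small $s$, Theorem \ref{model} iv) shows that $A_0$ has positive distance from $\supp\mu_0$. By (F2), $A_T$ is disjoint from $\supp\mu_T$. Since $T\geq1$, it contains $B_d\cap\{\eta=0\}$. This proves i). \qed

\section{Third Step: The sheets near $y_*$}\label{third}

\subsection{Setup of Section \ref{third}}
Using \eqref{locmin}, fix $t_1$ with $\tau(y_*)<t_1<\min_{\partial K}\tau$. In the coordinates before recentering, define the tubes
$$\mathcal T_i(R)=\{(w,y+i\eta):\ \kappa_iy\in K,\ |w|^2+|\eta|^2\leq R^2\}.$$

\subsection{Main result}

\begin{thm}\label{crossing}
For every limit flow at $y_*$, the measure $\mu_T$ contains an $n$-plane through the origin.
\end{thm}

The theorem follows from the next proposition.

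\begin{prop}\label{tube}
For each large $R$ and all large $i$, we have $|\theta|>\alpha_0/2$ on $D^i_t\cap\mathcal T_i(R)$ for $0\leq t\leq t_1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{crossing}]
Since $R$ is arbitrary, Proposition \ref{tube} and (F1) give $|\theta|\geq\alpha_0/2$ almost everywhere on $\mu_t$, for almost every $t\in(\tau(y_*),t_1)$. So no curve of $\gamma$ has a horizontal tangent. By Theorem \ref{limits} ii), $\gamma$ is nonzero and its support consists of lines through the origin.
\end{proof}

\subsection{Proof of Proposition \ref{tube}}
At $t=0$ the inequality follows from Theorem \ref{model} iii) and the compactness of $K$. We show next that it holds on $\partial\mathcal T_i(R)$.

Suppose it does not. Along a subsequence there are times $t_i\in(0,t_1]$ and points of $D^i_{t_i}\cap\partial\mathcal T_i(R)$ at which $|\theta|\leq\alpha_0/2$. Recenter at the projections of these points to the axis. We may assume that the corresponding $y^i$ converge to some $y\in K$, and that there is a limit flow. Write $\alpha=\alpha(y)$ and $\tau=\tau(y)$. The points now have bounded positions $\x_i$. Let $\Phi_i=\Phi(\x_i,t_i)$.

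For a smooth function $f\geq0$ of $\theta$, letting $t\uparrow t_i$ in (H3) shows that its value $f_i$ at the chosen point satisfies
\begin{equation}\label{pointwise}
f_i\leq\int_{D^i_0}f\,\Phi_i-\int_0^{t_i}\!\!\int_{D^i_t}f''(\theta)|H|^2\Phi_i+o(1).
\end{equation}
After passing to a subsequence, we are in one of two cases.

\medskip\noindent{\bf Case 1: $|w|^2+|\eta|^2=R^2$ at the chosen points.} Up to $o(1)$, the distance from $\x_i$ to one of the two planes, say $P^-$, is at least $R\sin\alpha_0$. Take $f=(\theta-\alpha)^2$. It is convex, and it tends to zero on the sheet of $D^i_0$ near $P^+$. So \eqref{pointwise} gives
$$\frac{\alpha_0^2}{4}\leq C\exp\left(-\frac{R^2\sin^2\alpha_0}{9t_1}\right)+o(1),$$
with $C$ depending only on $n$. This is impossible for large $R$.

\medskip\noindent{\bf Case 2: $y\in\partial K$.} Then $\tau>t_1$. Take $f=(\theta^2-\alpha^2)^2$. We have $f_i\geq(3\alpha_0^2/4)^2$, and the first term on the right of \eqref{pointwise} tends to zero. To reach a contradiction it is enough to prove that
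\begin{equation}\label{energy}
\int_0^{t_i}\!\!\int_{D^i_t}|H|^2\Phi_i\longrightarrow0.
\end{equation}

Fix $t_2\in(t_1,\tau)$ and let $\Phi=\Phi(0,t_2)$. By Theorem \ref{limits}, $\mu_0=\mu_{t_1}=P^++P^-$. Thus $\int_{D^i_0}\Phi\to2$ and $\liminf\int_{D^i_{t_1}}\Phi\geq2$. From (H3) with $f=1$ we obtain
$$\int_0^{t_1}\!\!\int_{D^i_t}|\x^\perp+2(t_2-t)H|^2\Phi\longrightarrow0.$$
By \eqref{keyeq}, the same holds with $\x^\perp+2(\tau-t)H$ in place of $\x^\perp+2(t_2-t)H$. The difference of these vectors is $2(\tau-t_2)H$, so $\int_0^{t_1}\!\int|H|^2\Phi\to0$.

Let $h>0$. For $t\leq t_i-h$ we have $\Phi_i\leq C_h\Phi$, so these times contribute $o(1)$ to \eqref{energy}. For the remaining times we use $\tau-t\geq\tau-t_1>0$ to write
$$|H|^2\leq C|\x|^2+C|\x^\perp-2(t-\tau)H|^2.$$
By Lemma \ref{key}, they contribute at most $Ch+o(1)$. Letting $h\to0$ proves \eqref{energy}.

\medskip
It remains to treat the interior of the tube. Fix a large $i$, and suppose there is a first time $t_0\leq t_1$ at which $|\theta|\leq\alpha_0/2$ at some point of the flow in $\mathcal T_i(R)$. By what we have shown, $t_0>0$ and the point lies in the interior of the tube. The flow is smooth, so a small connected neighborhood of this point in the domain $D^i$ is mapped into the tube during an interval $(t_0-h,t_0]$.

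On this neighborhood $|\theta|>\alpha_0/2$ before time $t_0$. So $\theta$ has one sign there, say $\theta>\alpha_0/2$. It solves the heat equation and reaches the value $\alpha_0/2$ at an interior point at time $t_0$. This contradicts the strong maximum principle. \qed

\section{Main Theorem}\label{main}

\begin{proof}[Proof of Theorem A]
We may assume that $\varepsilon$ is small, and we take $\delta=\pi/6+\varepsilon/2$. For each small $\kappa$ and all small $\ell$, the Lagrangian $L_{\kappa,\ell}$ is the image of $\Sigma$ under a Hamiltonian isotopy supported in $B_\varepsilon(p)$. It satisfies i), and $T(\kappa\ell)^2<\varepsilon$.

Suppose that none of these Lagrangians satisfies ii). Then each is a $C^\infty$ limit of Lagrangians whose flows are smooth for $0\leq t\leq T(\kappa\ell)^2$. Lemma \ref{local} provides an approximating sequence $(D^i_t)$.

Choose a continuous radial function $\zeta\geq0$ supported in $B_d$, with $\int_{\R^n}\zeta=1$. Define
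$$I_i(y)=\int_{D^i_T}\zeta(\x-y/\kappa_i),\qquad y\in Y.$$
This is a continuous function of $y$. By Theorem \ref{limits} i), $I_i(-y_*)\to0$. By Theorem \ref{crossing}, $\liminf I_i(y_*)\geq1$. So for large $i$ there is $y^i\in Y$ with $I_i(y^i)=1/2$.

A subsequence gives a limit flow at some $y\in Y$ with $\mu_T(\zeta)=1/2$. But Theorem \ref{limits} says that $\mu_T(\zeta)=0$ or $\mu_T(\zeta)\geq1$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary B]
Normalize $\theta_\Sigma=0$. Theorem A gives $L$ with a singular flow, $|\theta|<\pi/3$ and $\vol(L)<2\vol(\Sigma)$. Suppose $L$ is Hamiltonian isotopic to $L_1\#L_2$ with $L_1,L_2$ almost calibrated. Then
$$Z(L_1)+Z(L_2)=\vol(\Sigma),\qquad|Z(L_j)|\geq\vol(\Sigma).$$
So (S2) holds. If both phases $\phi(L_j)$ were in $(-\pi/3,\pi/3)$, the real part of $Z(L_1)+Z(L_2)$ would exceed $\vol(\Sigma)$. So (S1) holds too.

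The hypothesis is satisfied by $\Sigma=\R^n/\Z^n$ in $M=\C^n/(\Z+i\Z)^n$, since $\vol(\Sigma)=1$ and all periods lie in $\Z+i\Z$.

For a simply connected example, take a K3 surface whose Picard group is generated by a smooth rational curve $\Sigma$. Give it a Ricci-flat K\"ahler metric and a normalized holomorphic $2$-form $\varpi$. Rotate the hyperk\"ahler structure so that the K\"ahler form becomes $\re(e^{is}\varpi)$. Then $\Sigma$ is special Lagrangian. For all but countably many $s$, every integral class annihilated by $\re(e^{is}\varpi)$ is annihilated by $\varpi$. Every Lagrangian class is then a multiple of $[\Sigma]$.
\end{proof}

\section{Small oscillation}\label{small}

In this section $\Sigma$ is as in Theorem C and $\theta_\Sigma=0$. Lagrangians that are Hamiltonian isotopic to $\Sigma$ carry the lift of $\theta$ transported from $\Sigma$.

We need one consequence of Floer theory; see \cite{FOOO} and \cite[Section 2.5]{joyce}. If $L$ and $L'$ are transverse and Hamiltonian isotopic to $\Sigma$, then $HF^0(L,L')\cong HF^0(\Sigma,\Sigma)\neq0$. So some intersection point has degree zero. The degree of a point is $(\phi_1+\dots+\phi_n+\theta_L-\theta_{L'})/\pi$, where the $\phi_j\in(0,\pi)$ are the characteristic angles. Therefore
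\begin{equation}\label{floer}
\theta_L<\theta_{L'}\quad\text{at some point of }L\cap L'.
\end{equation}

The first lemma is a form of the Thomas--Yau uniqueness argument \cite{TY}. Quantitative results of this kind were proved by Li \cite{li}.

\begin{lemm}\label{unique}
Suppose that $L_i$ are Hamiltonian isotopic to $\Sigma$ and that the oscillation of $\theta_{L_i}$ tends to zero. Then $L_i\to\Sigma$ as Radon measures.
\end{lemm}

\begin{proof}
Since $\int_{L_i}\Omega=\vol(\Sigma)$, there are integers $k_i$ with $\theta_{L_i}-2\pi k_i\to0$ uniformly. A subsequence converges to an integral cycle $S$. As $\cos\theta_{L_i}\to1$, the cycle $S$ is calibrated by $\re\Omega$, it has mass $\vol(\Sigma)$, and the volume measures converge to $\|S\|$.

For $q\in L_i$ let $v(r)=\vol(L_i\cap B_r(q))$. For small $r$, Stokes' theorem and the isoperimetric inequality give
$$v\leq2\int_{L_i\cap B_r(q)}\re\Omega\leq C(v')^{n/(n-1)},$$
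and so $v(r)\geq r^n/C$. (When $n=1$ this bound is immediate.) Hence the $L_i$ accumulate only on $\supp S$.

Suppose that some point of $\Sigma$ is not in $\supp S$. Then a ball $B$ around it misses $L_i$ for large $i$. Choose $f$ on $\Sigma$ with $\Delta f=1$ outside a smaller concentric ball. Let $\Sigma_s$ be the graph of $s\,df$ in a Weinstein neighborhood, so that $\theta_{\Sigma_s}=s\Delta f+O(s^2)$.

If $k_i\leq0$, fix a small $s>0$. For large $i$ we have $\theta_{L_i}<s/2<\theta_{\Sigma_s}$ at every point of $L_i\cap\Sigma_s$. After a small perturbation to achieve transversality, this contradicts \eqref{floer} for the pair $(\Sigma_s,L_i)$. If $k_i>0$, take $s<0$ and use the pair $(L_i,\Sigma_s)$.

Thus $\Sigma\subset\supp S$. The density of $S$ is at least one on its support, and its mass is $\vol(\Sigma)$. So $\|S\|$ is the volume measure of $\Sigma$.
\end{proof}

\begin{lemm}\label{ratios}
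For every small $\epsilon>0$ there are $\delta_0,r_1>0$ with the following property. If $L$ is Hamiltonian isotopic to $\Sigma$ and has oscillation less than $\delta_0$, then its density ratios in all balls of $\R^N$ of radius at most $r_1$ are less than $1+\epsilon$.
\end{lemm}

\begin{proof}
Choose $r_1$ so that the density ratios of $\Sigma$ at scales at most $r_1$ are less than $1+\epsilon/2$. Suppose that $L_i$ are counterexamples with oscillation tending to zero. Let $r_i\leq r_1$ be the largest radius of a closed ball in which $L_i$ has density ratio at least $1+\epsilon$. By Lemma \ref{unique}, $r_i\to0$.

Rescale these balls to unit size. As in the proof of Lemma \ref{unique}, a subsequence converges, as currents and as measures, to a calibrated integral cycle in an affine copy of $\C^n$. Its density at infinity is at most $1+\epsilon$. For small $\epsilon$, monotonicity and Allard's theorem \cite{allard} show that it is a plane of multiplicity one. But its density ratio in the closed unit ball is at least $1+\epsilon$, which is a contradiction.
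\end{proof}

\begin{proof}[Proof of Theorem C]
By Lemma \ref{ratios} and the bound $\vol(L)\leq2\vol(\Sigma)$, we can choose $\delta_0$ and $s_0>0$ so that the Gaussian density ratios of $L$ at scales up to $2\sqrt{s_0}$ are as close to one as we wish. The monotonicity formula and White's regularity theorem \cite{white05} then show that the flow is smooth and embedded on $[0,s_0]$. They also give uniform bounds for the second fundamental form and its derivatives on $[s_0/2,s_0]$.

The velocity of the flow is exact and the $L_t$ are embedded, so they are Hamiltonian isotopic to $\Sigma$. The oscillation of $\theta$ does not increase. The argument can therefore be repeated from any later time, and the flow exists for all time with uniform bounds.

Since $\int_0^\infty\!\int|H|^2<\infty$, these bounds give $\sup|H|\to0$. They also bound the intrinsic diameter of $L_t$. Hence the oscillation of $\theta$ tends to zero. By Lemma \ref{unique}, $L_t\to\Sigma$ as measures, and the curvature bounds make the convergence smooth.
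\end{proof}

\section{Appendix}

We use the notation of Section \ref{setup}.

\begin{lemm}\label{local}
Suppose that, for every small $\kappa$, there are arbitrarily small $\ell$ for which $L_{\kappa,\ell}$ is a $C^\infty$ limit of Lagrangians whose flows are smooth for $0\leq t\leq T(\kappa\ell)^2$. Then there is an approximating sequence.
\end{lemm}

\begin{proof}
Fix $\kappa$ and work in the dilated manifold, where the flows are smooth on $[0,T]$. We choose $R$ large in terms of $\kappa$, and then $\ell$ small in terms of $\kappa$ and $R$. Finally we choose an initial Lagrangian with a smooth flow, as close to $L_{\kappa,\ell}$ as needed. Constants $C$ may depend on $\kappa$, but not on $R$ or $\ell$.

Take $R$ so large that $\kappa^{-1}L^\kappa$ equals $\R^n$ outside $B_{R/2}$ and that $Y/\kappa\subset B_{R/4}$. Let $D_0$ be the disc in the initial Lagrangian that corresponds to $\kappa^{-1}L^\kappa\cap B_R$, and let $D_t$ be its image under the flow.

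\medskip\noindent{\bf The boundary.} We use the pseudolocality theorem of Chen and Yin \cite[Theorem 7.5]{CY}. In an ambient space of bounded geometry, if the initial submanifold is a graph with $|A|\leq1/r$ in a ball of radius $r$ centered on it, then $|A|\leq1/(\epsilon r)$ in the concentric ball of radius $\epsilon r$ for $t\leq\epsilon^2r^2$, where $\epsilon$ is a fixed constant.

Apply this with $r=R/4$ at the points of $\partial D_0$. Together with interior estimates, it gives $|A|\leq C/R$ and $|\nabla A|\leq C/(R\sqrt t)$ along $\partial D_t$ for $t\leq T$. So the boundary moves by $O(1/R)$, and its angle changes by $O(1/R)$. The maximum principle for $|\x|^2$ keeps $D_t$ in $B_{2R}$, hence in the chart. The maximum principle for $\theta$ gives $|\theta|\leq\delta$.

\medskip\noindent{\bf The evolution equations.} In a Darboux chart the primitives can be chosen with $\partial_t\beta=\lambda(H)-2\theta$, and
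$$\Delta\beta=\lambda(H)+\sum_j\nabla_{e_j}\lambda(e_j),$$
where $(e_j)$ is an orthonormal tangent frame. The last sum vanishes for the Euclidean metric. So it tends to zero uniformly on $B_{2R}$ as $\ell\to0$. The same is true of $(\partial_t-\Delta)\eta$ and of the error in the last identity of \eqref{evol}.

On $D_0$ we have $|\beta|\leq CR^2$, and on $\partial D_t$ we have $|\partial_t\beta|\leq C$. The maximum principle gives $|\beta|\leq CR^2$ on $D_t$, also after recentering. It follows that the errors in (H2) tend to zero as $\ell\to0$.

\medskip\noindent{\bf Monotonicity.} In $\R^N$ the flow has velocity $H=\bar H+\mathbf e$, where $\bar H$ is the Euclidean mean curvature and $|\mathbf e|\leq C\ell$. Huisken's formula with a forcing term (see \cite[Lemma 2.1]{neves13}) reads
\begin{multline*}
\frac{d}{dt}\int_{D_t}f\Phi=\int_{D_t}\left(\partial_tf-\Delta f+\frac{|\mathbf e|^2}{4}f\right)\Phi\\
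-\int_{D_t}f\left|H-\frac{\mathbf e}{2}+\frac{(\x-\x_0)^\perp}{2(t_0-t)}\right|^2\Phi+\int_{\partial D_t}(\Phi\,\partial_{\mathbf n}f-f\,\partial_{\mathbf n}\Phi),
\end{multline*}
where $\mathbf n$ is the outer conormal.

For the functions in (H3), $f$ is bounded on $D_t$, and $\nabla f$ on $\partial D_t$, by $C$ times a power of $R$. The center $\x_0$ is at distance at least $R/4$ from $\partial D_t$. So the boundary term is $O(e^{-R^2/C})$. The area ratios of $D_0$ are bounded by Lemma \ref{cutoff}, so the case $f=1$ gives $\int_{D_t}\Phi\leq C$. Consequently the terms involving $\mathbf e$ tend to zero as $\ell\to0$, once the factor $1/2$ in (H3) is used to absorb the cross term.

\medskip
Now take $\kappa_i\to0$. For each $i$ choose $R_i\geq i/\kappa_i$, then $\ell_i$, then the initial Lagrangian, so that all the errors above are at most $1/i$. We also make $D^i_0$ so close to $\kappa_i^{-1}L^{\kappa_i}\cap B_{R_i}$ that i)--iv) of Theorem \ref{model} persist. Then (H1)--(H3) hold.
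\end{proof}

\begin{thebibliography}{99}

\bibitem{allard} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{AA} W. K. Allard and F. J. Almgren, \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. 34 (1976), 83--97.

\bibitem{CY} B.-L. Chen and L. Yin, \emph{Uniqueness and pseudolocality theorems of the mean curvature flow}, Comm. Anal. Geom. 15 (2007), 435--490.

\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP Studies in Advanced Mathematics 46, 2009.

\bibitem{huisken} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

\bibitem{ilmanen} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994), no. 520.

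\bibitem{joyce} D. Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. 2 (2015), 1--62.

\bibitem{JLT} D. Joyce, Y.-I. Lee and M.-P. Tsui, \emph{Self-similar solutions and translating solitons for Lagrangian mean curvature flow}, J. Differential Geom. 84 (2010), 127--161.

\bibitem{li} Y. Li, \emph{Quantitative Thomas--Yau uniqueness}, arXiv:2207.08047.

\bibitem{LO} J. D. Lotay and G. Oliveira, \emph{Neck pinch singularities and Joyce conjectures in Lagrangian mean curvature flow with circle symmetry}, arXiv:2305.05744.

\bibitem{LSS} J. D. Lotay, F. Schulze and G. Sz\'ekelyhidi, \emph{Ancient solutions and translators of Lagrangian mean curvature flow}, Publ. Math. Inst. Hautes \'Etudes Sci. 140 (2024).

\bibitem{neves07} A. Neves, \emph{Singularities of Lagrangian mean curvature flow: zero-Maslov class case}, Invent. Math. 168 (2007), 449--484.

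\bibitem{neves13} A. Neves, \emph{Finite time singularities for Lagrangian mean curvature flow}, Ann. of Math. 177 (2013), 1029--1076.

\bibitem{SZ} N. C. Saldanha and P. Z\"uhlke, \emph{On the components of spaces of curves on the 2-sphere with geodesic curvature in a prescribed interval}, Internat. J. Math. 24 (2013).

\bibitem{smoczyk} K. Smoczyk, \emph{A canonical way to deform a Lagrangian submanifold}, arXiv:dg-ga/9605005.

\bibitem{SS} M. Stolarski and W.-B. Su, \emph{Finite-time singularities of Lagrangian mean curvature flow with quantitatively precise dynamics}, arXiv:2607.03152.

\bibitem{sz} G. Sz\'ekelyhidi, \emph{Generic neck pinch singularities along 2D Lagrangian mean curvature flow}, arXiv:2602.15771.

\bibitem{TY} R. P. Thomas and S.-T. Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. 10 (2002), 1075--1113.

\bibitem{white05} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005), 1487--1519.

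\bibitem{white24} B. White, \emph{The avoidance principle for noncompact hypersurfaces moving by mean curvature flow}, arXiv:2401.13966.

\end{thebibliography}

\end{document}
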